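\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\def\ve{\varepsilon}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\def\LL{{\mathcal L}}
\def\PP{{\mathcal P}}
\def\EE{{\mathcal E}}
\def\mfS{{\mathfrak S}}
\def\mm{{\mathfrak m}}
\def\Li{\operatorname{Li}_2}
\newtheorem{Thm}{Theorem}
\newtheorem{Aux}{Theorem}
\renewcommand{\theAux}{\Alph{Aux}}
\newtheorem{Lem}{Lemma}

\begin{document}

\title{Primes in translates of a sparse set.\\
The exceptional set in Goldbach's problem\\ in long and short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $E(X)$ be the number of even integers in $[4,X]$ which are not sums of two primes. Assuming the Generalized Riemann Hypothesis (GRH), Hardy and Littlewood \cite{HL} proved that
\beq
E(X)\ll_\ve X^{1/2+\ve}.
\eeq
An unconditional power saving was first obtained by Montgomery and Vaughan \cite{MV}. After several explicit versions of their theorem, Pintz \cite{Pin} reached
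\beq
E(X)<X^{0.72}\qquad(X>X_0),
\eeq
and Zhao \cite{Zh} lowered the exponent to $0.7$.

In 2026 OpenAI \cite{OAI} proved that no Dirichlet $L$-function vanishes for $\operatorname{Re}s>7/8$. From a zero-free half-plane Pintz and Alth\"ofer \cite{PA} derived the exponent $7/12+\ve$. Li and Liu \cite{LL} then obtained
\beq
E(X)\ll X^{1/2}(\log X)^{100},
\eeq
which matches the classical conditional exponent. We use the same half-plane, and no unproved hypothesis, to go well below the square root.

\begin{Thm}\label{th:1}
For every $\ve>0$ we have $E(X)\ll_\ve X^{10/77+\ve}$. In particular, for all sufficiently large $X$,
\beq
E(X)<X^{0.13}.
\eeq
\end{Thm}

Such a bound leaves open whether the exceptions could cluster in one short interval. For $H=X^\vartheta$, $1/5<\vartheta\le1$, Matom\"aki \cite{Mat} showed that $E(X+H)-E(X)\ll H^{1-\delta}$ with some $\delta=\delta(\vartheta)>0$. Under GRH, Kaczorowski, Perelli and Pintz \cite{KPP} obtained $H^{1/2}$ times a power of $\log X$. Our method also applies to this question.

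\begin{Thm}\label{th:2}
Uniformly for $X^{7/12}\le H\le X$ we have
\beq
E(X+H)-E(X)\ll H^{1/7}.
\eeq
In particular, all but $O(X^{1/12})$ even integers in $(X,X+X^{7/12}]$ are sums of two primes.
\end{Thm}

The natural goal, short of Goldbach's conjecture, is $E(X)\ll_\ve X^\ve$. We do not reach it; the obstacle is described at the end of Section~3.

\section{Notation. The role of the zero-free half-plane}

We write $\PP$ for the set of primes, $P^-(n)$ for the least prime factor of $n$, and $e(x)=e^{2\pi ix}$. The singular series of Goldbach's problem is $\mfS(N)$. For functions on $\mathbb Z$, the symbol $*$ denotes additive convolution, $\|f\|^2=\sum|f(n)|^2$ and $\widehat f(\alpha)=\sum f(n)e(n\alpha)$. The uniform probability measure on a finite set $S$ is $u_S$.

Let $Y$ be large and let $U\in[7,8)$ be fixed. Put
\beq
\LL=\log Y,\qquad Q=\exp(\LL^{1/4}),\qquad z_0=\exp(\LL^{1/2}),\qquad z=Y^{1/U},
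\eeq
\beq
V=\prod_{p<z_0}\Bigl(1-\frac1p\Bigr),\qquad \nu(n)=V^{-1}1_{P^-(n)\ge z_0}.
\eeq
A quantity is called \emph{negligible} if it is $O_A(Y\LL^{-A})$ for every $A$. The major arcs consist of the $\alpha\in\mathbb R/\mathbb Z$ within $Q^{10}/Y$ of a fraction with denominator at most $Q$. Their complement is $\mm$. Throughout, $S$ is a non-empty set of integers in $[-Y,Y]$, and
\beq
\Xi_S(f)=\int_\mm|\widehat f(\alpha)|^2|\widehat u_S(\alpha)|^2\,d\alpha .
\eeq
Thus $\Xi_S^{1/2}$ is a seminorm, and $\Xi_S(f)\le\|u_S*f\|^2\le\|f\|^2$.

The following result is quoted from the preprint \cite{OAI}.

\begin{Aux}\label{th:A}
No Dirichlet $L$-function has a zero with $\operatorname{Re}s>7/8$.
\end{Aux}

By the truncated explicit formula and partial summation it gives, for every character $\chi$ modulo $q$, every real $t$ and $x\ge2$,
\beq\label{eq:char}
\sum_{p\le x}\chi(p)p^{-it}=1_{\chi=\chi_0}\int_2^x\frac{y^{-it}}{\log y}\,dy
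+O\bigl(x^{7/8}\log^2(qx(|t|+2))\bigr).
\eeq
We will apply this with $q$ far larger than $x$.

For Theorem~\ref{th:2} we combine Theorem~\ref{th:A} with Huxley's density estimate $\sum_{\chi\bmod q}N(\sigma,T,\chi)\ll(qT)^{12(1-\sigma)/5+\ve}$ (see \cite{Hux}). Suppose that $X^{7/12+\ve}\le Y\le X$, that $q\le X^{o(1)}$ and that $(a,q)=1$. The explicit formula then yields, with some $c=c(\ve)>0$,
\beq\label{eq:short}
\sum_{p\in J,\ p\equiv a\,(q)}\log p=\frac{|J|}{\varphi(q)}+O(Y^{1-c})
\eeq
for every interval $J\subset[X/2,2X]$ of length at most $Y$.

Let
\beq
w=\LL(\log\LL)^{-1/2},\qquad W=\prod_{p\le w}p=Y^{o(1)}.
\eeq
An integer $0<|g|\le Y^2$ has $O(\LL/\log\LL)$ distinct prime factors. Hence
\beq\label{eq:div}
\sum_{p\mid g,\ p>w}\frac1p=o(1),\qquad
\sum_{q\mid g}q^{-9/10}\le\exp\bigl(O(\LL^{1/10})\bigr)=Q^{o(1)}.
\eeq

Both theorems will be proved by contradiction. If one of them fails, the box principle gives an $\ve>0$, a sequence of values $Y\to\infty$ and sets $\EE$ of even numbers, none of them a sum of two primes, such that
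\beq\label{eq:E}
\EE\subset[N_0,N_0+Y/\LL],\qquad N\equiv N_0\ (\mathrm{mod}\ W)\ \ (N\in\EE),\qquad|\EE|\ge zY^{2\ve}.
\eeq
The parameters are as follows.

\medskip\noindent
{\bf Case 1} (Theorem~\ref{th:1}). We take $U=7.7$. After a dyadic dissection, $N_0$ and $\EE$ lie in $(Y/2,Y]$.

\smallskip\noindent
{\bf Case 2} (Theorem~\ref{th:2}). We take $U>7$ sufficiently close to $7$, then $\ve$ sufficiently small, and $Y=\max(H,X^{7/12+\ve})$. Here $N_0$ and $\EE$ lie in $(X,2X]$.

\section{Methods}

The works \cite{Pin}, \cite{Zh}, \cite{PA} and \cite{LL} bound the mean square of the minor arc contribution over all $N\le X$. We keep the sparse set $\EE$ and study the primes in its translates. There are three steps.

\medskip\noindent
{\bf Step 1.} Averaging over an arbitrary set $S$ of shifts removes the minor arcs from two kinds of sums. These are the sums of type I with level up to about $(Y|S|)^{1/2}$, and the bilinear sums with a prime variable up to about $|S|$. For the latter, a weighted Cauchy inequality replaces $S$ by an arithmetic progression, where \eqref{eq:char} applies. The use of a short prime factor is in the spirit of Matom\"aki and Radziwi\l\l\ \cite{MR}, and dilations of frequencies by such factors occur in \cite{MRT}.

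\smallskip\noindent
{\bf Step 2.} From these sums we build an approximation to the indicator function of the primes, as in the prime-detecting sieves of \cite{Har} and \cite{FM}. It is neither a minorant nor a majorant. For Theorem~\ref{th:1} we only require that its absolute mass on composite numbers be less than its mass on primes.

\smallskip\noindent
{\bf Step 3.} A transference argument, related to that of Green \cite{Gre}, shows that the primes in effect occupy more than half of the translates. Two such sets must meet. This needs non-linear test functions, which we control through the asymmetric Balog--Szemer\'edi--Gowers theorem.

\medskip
The limitation lies in Step 1. We have no bilinear estimate for variables longer than $|S|$, and for sets much smaller than $Y^{0.13}$ our approximation in Step 2 is not accurate enough.

\section{Auxiliary results}

The first two results make up Step 1. All estimates are uniform in $S$.

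\begin{Aux}\label{th:B}
Let $\kappa$ be supported on an interval of length at most $Y$, with supremum and total variation $O(1)$. Let $L\le Y^{3/5}$, let $c_l\ll\LL^{O(1)}$ be supported on $l\le L$, and put
\[
f(n)=\kappa(n)\sum_{l\mid n}c_l,\qquad \gamma_q=\sum_{q\mid l}\frac{c_l}l .
\]
If $|S|\ge Y^\ve\max(1,L^2/Y)$, then $\Xi_S(f)$ is negligible. If also $\gamma_q=0$ for all $q\le Q$, then $\|u_S*f\|^2$ is negligible.
\end{Aux}

\begin{Aux}\label{th:C}
Let $z_0/2\le M\le z$ and $M<M'\le2M$, and let $\mathcal M$ be the set of primes in $(M,M']$. Let $b(n)\ll1$ be supported on those $n\in[Y/(5M),Y/M]$ with $P^-(n)>M$. Put
\[
f(x)=\sum_{mn=x,\ m\in\mathcal M}b(n).
\]
If $|S|\ge MY^\ve$, then $\Xi_S(f)$ is negligible.
\end{Aux}

We now define the sieve weight. Put $v=(U-1)/2$, and let $\rho$ be the indicator function of
\beq
[0,v)\cup(U/2,v+1).
\eeq
Apart from finitely many points of $[0,U]$,
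\beq\label{eq:sym}
\rho(s)+\rho(U-s)=1.
\eeq
Let
\beq\label{eq:h}
h_0(n)=\sum_{d\mid n,\ P^-(d)\ge z}\mu(d)\rho\Bigl(\frac{\log d}{\log z}\Bigr),\qquad h(n)=h_0(n)1_{P^-(n)\ge z}.
\eeq
Both functions are bounded for $n\le2Y$. On $[Y/5,Y]$ we may write
\beq
h=1_\PP+h_+-h_-,
\eeq
where $h_+$ and $h_-$ are the positive and negative parts of $h$ on composite numbers. Their masses will be
\beq\label{eq:eta}
\eta_\pm=\sum_{k=2}^7\frac U{k!}\int\limits_{\substack{t_1+\dots+t_k=U\\ t_i\ge1}}
\max(\pm H_k(\mathbf t),0)\,\frac{dt_1\cdots dt_{k-1}}{t_1\cdots t_k},
\eeq
where
\[
H_k(\mathbf t)=\sum_{A\subset\{1,\dots,k\}}(-1)^{|A|}\rho\Bigl(\sum_{i\in A}t_i\Bigr).
\]
We put $\eta_0=1+\eta_+-\eta_-$.

\begin{Aux}\label{th:D}
There is a function $\delta(x)=\eta_0+o(1)$ on $[Y/5,Y]$ with the following property. For every interval $J\subset[Y/5,Y]$ and every $S$ with $|S|\ge zY^\ve$, the quantity
\[
\bigl\|u_S*\bigl(1_J\cdot(\LL h-\delta\nu)\bigr)\bigr\|^2
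\]
is negligible.
\end{Aux}

\begin{Aux}\label{th:E}
For $U=7.7$ we have $\eta_++\eta_-<1$. For $U\ge7$ sufficiently close to $7$ we have $6\eta_++\eta_-<1$.
\end{Aux}

The next result passes from a single average to products of averages. It has no arithmetic content.

\begin{Aux}\label{th:F}
Let $\theta>0$ be fixed. Let $Y\to\infty$ along a sequence, and let $D\subset[0,Y/\LL]$ be sets of integers with $|D|\ge Y^\theta$. Along a subsequence there are sets $D'\subset D$, with $|D'|\ge Y^{-o(1)}|D|$, which have the following property.

Fix $\ve>0$ and $j\ge1$. Let $f,g_1,\dots,g_j$ be real functions bounded by $\LL^{O(1)}$, with $f$ supported in $[0,Y]$. If $\|u_S*f\|^2$ is negligible uniformly for $|S|\ge Y^{\theta-\ve}$, then
\beq\label{eq:prod}
\sum_nf(n)\prod_{i=1}^j(u_{D'}*g_i)(n)
\eeq
is negligible.
\end{Aux}

Finally we quote two known results. The first is \cite[Corollary 2.36]{TV}.

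\begin{Aux}\label{th:G}
Let $A,B$ be finite sets of integers with $\|1_A*u_B\|^2\ge2\alpha|A|$ and $|A|\le L|B|$, where $0<\alpha\le1$ and $L\ge10$. For every $\ve>0$ there are $K\ll_\ve\alpha^{-O_\ve(1)}L^\ve$ and subsets $A'\subset A$, $B'\subset B$ such that $|A'|\ge|A|/K$, $|B'|\ge|B|/K$ and
\[
|A'+kB'-kB'|\le K^{2k}|A|\qquad(k\ge1).
\]
\end{Aux}

Here $kB'$ is the $k$-fold sumset. The second is the fundamental lemma of sieve theory \cite[Lemma 6.8]{FI}. For a sieve of dimension $r$ with dimension constant $K$, sifting limit $y$ and level $y^s$, where $s\ge9r+1$, it provides upper and lower weights bounded by $1$ whose main terms have relative error at most $e^{9r-s}K^{10}$.

\section{Proof of Theorems B and C}

Write
\beq
|\widehat u_S(\alpha)|^2=\sum_xr_S(x)e(x\alpha).
\eeq
Then $r_S$ is a probability measure on $[-2Y,2Y]$, and $r_S(0)=1/|S|$.

\begin{proof}[Proof of Theorem~\ref{th:B}]
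We have
\[
f(n)=\kappa(n)\sum_{q\le L}\gamma_q\sum_{(a,q)=1}e(an/q),\qquad\gamma_q\ll\LL^{O(1)}/q,
\]
and $\widehat\kappa(\beta)\ll\min(Y,1/\|\beta\|)$. The transform of the part with $q\le Q$ therefore has norm $\ll\LL^{O(1)}Q(Y/Q^{10})^{1/2}$ in $L^2(\mm)$. It remains to show that $\|u_S*f_R\|^2$ is negligible, where $f_R$ is the part with $R<q\le2R$ and $Q\le R\le L$.

Let $\|g\|=1$, with $g$ supported on an interval of length $3Y$ that contains the support of $u_S*f_R$. Expand $\kappa$ as a Fourier integral and use $\int|\widehat\kappa|\ll\LL$. This gives
\beq\label{eq:dual}
\sum_n(u_S*f_R)(n)g(n)\ll\frac{\LL^{O(1)}}R\sup_\beta\sum_{R<q\le2R}\sum_{(a,q)=1}
\Bigl|\widehat u_S\Bigl(\frac aq+\beta\Bigr)\widehat g\Bigl(\frac aq+\beta\Bigr)\Bigr|.
\eeq
By the large sieve, the sum of $|\widehat g|^2$ over these points is $O(Y+R^2)$. The sum of $|\widehat u_S|^2$ is at most
\[
\sum_{R<q\le2R}q\sum_{q\mid x}r_S(x)\ll R\Bigl(\frac R{|S|}+\tau_*\Bigr),
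\]
where $\tau_*$ is the largest number of divisors up to $2R$ of an integer in $[1,2Y]$. By \eqref{eq:div} and the divisor bound, $\tau_*\ll\min(R^{9/10}Q^{o(1)},Y^{o(1)})$. Cauchy's inequality in \eqref{eq:dual} now gives
\[
\|u_S*f_R\|^2\ll\LL^{O(1)}\Bigl(\frac1{|S|}+\frac{\tau_*}R\Bigr)(Y+R^2)
\ll\LL^{O(1)}\Bigl(\frac{Y+L^2}{|S|}+YQ^{-1/20}\Bigr).\qedhere
\]
\end{proof}

For Theorem~\ref{th:C} we need two lemmas. The first is a form of Gallagher's lemma.

\begin{Lem}\label{lem:1}
Let $\varpi$ be a finite complex measure on $[Y/5,2Y]$, and let $F(t)=\int x^{-it}d\varpi(x)$. For $T\ge1$,
\[
\int_{|\beta|\le T/Y}\Bigl|\int e(\beta x)\,d\varpi(x)\Bigr|^2d\beta\ll\frac1Y\int_{\mathbb R}\min\Bigl(1,\frac{T^2}{t^2}\Bigr)|F(t)|^2dt.
\]
\end{Lem}

\begin{proof}
Fix a smooth $\psi$ supported in $[1/10,3]$ and equal to $1$ on $[1/5,2]$. By Mellin inversion,
\[
\int e(\beta x)\,d\varpi(x)=\frac1{2\pi}\int F(t)\Psi(\beta,t)\,dt,\qquad
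\Psi(\beta,t)=\int\psi\Bigl(\frac yY\Bigr)e(\beta y)y^{it}\frac{dy}y.
\]
For the part $|t|\le100T$, apply Plancherel's theorem in $\beta$ and then in $\log y$. This gives $O(Y^{-1}\int_{|t|\le100T}|F|^2)$. For $|t|>100T$, integration by parts gives $\Psi\ll t^{-2}$. By Cauchy's inequality this part contributes $O(Y^{-1}\int_{|t|>100T}|F|^2t^{-2})$.
\end{proof}

\begin{Lem}\label{lem:2}
Let $f$ be as in Theorem~\ref{th:C}, and let $1\le g\le2Y/M$. Then
\[
\int_{\alpha\in\mm,\ \|g\alpha\|\le M^{-7/8}}|\widehat f(\alpha)|^2d\alpha\ll Y\LL^{O(1)}Q^{-1/20}.
\]
\end{Lem}

\begin{proof}
We have $f\ll\LL$, and all prime factors of an integer in the support of $f$ exceed $M$. Only $O(Y\LL/M)$ of these integers are not coprime to $g$, and by Parseval's identity we may discard them.

Write $\alpha=a/g+\beta$ with $|\beta|\le T/Y$, where $T=YM^{-7/8}/g\ge1$. Then
\beq\label{eq:exp}
\widehat f(\alpha)=\frac1{\varphi(g)}\sum_{\chi\bmod g}\tau_a(\overline\chi)\sum_xf(x)\chi(x)e(\beta x),
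\eeq
where $\tau_a(\overline\chi)=\sum_{r\bmod g}\overline\chi(r)e(ar/g)$. From the inner sum for $\chi=\chi_0$ we split off
\[
f_0(\beta)=\sum_nb(n)\chi_0(n)\int_M^{M'}\frac{e(\beta ny)}{\log y}\,dy\ll\min(Y,1/|\beta|).
\]
Its coefficient in \eqref{eq:exp} is $\mu(q)/\varphi(q)$, where $q=g/(a,g)$. If $q\le Q$, then $|\beta|>Q^{10}/Y$ on $\mm$. By \eqref{eq:div}, the term $f_0$ therefore contributes
\[
\ll\frac Y{Q^{10}}\sum_{q\le Q}\frac1{\varphi(q)}+Y\sum_{q\mid g,\ q>Q}\frac1{\varphi(q)}\ll YQ^{-1/20}.
\]

For every $\chi$, what remains of the inner sum is the Fourier transform of a measure on $[Y/5,2Y]$. Its Mellin transform is $A_\chi(t)B_\chi(t)$, where
\[
A_\chi(t)=\sum_{m\in\mathcal M}\chi(m)m^{-it}-1_{\chi=\chi_0}\int_M^{M'}\frac{y^{-it}}{\log y}\,dy,\qquad
B_\chi(t)=\sum_nb(n)\chi(n)n^{-it}.
\]
By \eqref{eq:char}, $A_\chi(t)\ll M^{7/8}\log^2(Y(|t|+2))$. The mean value theorem \cite[Chapter 6]{Mon} gives, for $T'\ge1$,
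\[
\sum_\chi\int_{-T'}^{T'}|B_\chi(t)|^2dt\ll(gT'+Y/M)Y/M.
\]
Also $\sum_a\tau_a(\chi)\overline{\tau_a(\chi')}=g\varphi(g)1_{\chi=\chi'}$. Summing over $a$ and using Lemma~\ref{lem:1}, we bound the remaining contribution by
\[
\frac{\LL^{O(1)}}Y\,M^{7/4}\Bigl(gT+\frac YM\Bigr)\frac YM\ll Y\LL^{O(1)}M^{-1/8}.
\]
This suffices, since $M\ge z_0/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:C}]
Define the non-negative function
\beq\label{eq:Delta}
\Delta(\beta)=\sum_{m\in\mathcal M}\frac1m\sum_{i\bmod m}\Bigl|\widehat u_S\Bigl(\frac{\beta+i}m\Bigr)\Bigr|^2
=\sum_{m\in\mathcal M}\sum_{g\in\mathbb Z}r_S(mg)e(g\beta).
\eeq
With the convention $0/0=0$, the substitution $\beta=m\alpha$ gives
\[
\sum_{m\in\mathcal M}\int_0^1\frac{|\widehat u_S(\alpha)|^2|\widehat b(m\alpha)|^2}{\Delta(m\alpha)}\,d\alpha\le\|b\|^2\ll\frac YM .
\]
Now $\widehat f(\alpha)=\sum_{m\in\mathcal M}\widehat b(m\alpha)$. Insert this for one of the two factors $\widehat f$ in $\Xi_S(f)$. By Cauchy's inequality and $|\widehat u_S|\le1$,
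\beq\label{eq:CS}
\Xi_S(f)^2\ll\frac YM\int_\mm|\widehat f(\alpha)|^2\sum_{m\in\mathcal M}\Delta(m\alpha)\,d\alpha .
\eeq

Since $\Delta\ge0$, we may extend the last sum to all integers with Fej\'er's weights. Let $K$ be the Fej\'er kernel of order $\lceil4M\rceil$. Then \eqref{eq:Delta} gives
\beq\label{eq:Fejer}
\sum_{m\in\mathcal M}\Delta(m\alpha)\le2\sum_{m\in\mathcal M}\sum_gr_S(mg)K(g\alpha).
\eeq
The terms with $g=0$ total $O(M^2/|S|)$. In the other terms $|g|\le2Y/M$. Their coefficients total $O(\LL)$, because a non-zero integer in $[-2Y,2Y]$ has $O(\LL)$ prime factors.

We have $K(x)\ll M$ everywhere, and $K(x)\ll M^{3/4}$ when $\|x\|>M^{-7/8}$. Hence \eqref{eq:CS}, \eqref{eq:Fejer}, Lemma~\ref{lem:2} and $\|f\|^2\ll Y\LL^2$ yield
\[
\Xi_S(f)^2\ll Y^2\LL^{O(1)}\Bigl(\frac M{|S|}+Q^{-1/20}\Bigr).\qedhere
\]
\end{proof}

\section{Proof of Theorem D}

Put $D_0=\exp(\LL^{2/3})$. Let $\gamma_g$ equal $1$, $\eta_+$, $\eta_-$ for $g=1_\PP$, $h_+$, $h_-$, respectively.

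\begin{Lem}\label{lem:3}
For each of these $g$ there is a function $\delta_g(x)=\gamma_g+o(1)$, of total variation $O(1)$ on $[Y/5,Y]$, such that
\[
\LL\sum_{n\in J,\ n\equiv a\,(q)}g(n)=\frac1{\varphi(q)}\int_J\delta_g(x)\,dx+O(Y^{0.99})
\]
for all intervals $J\subset[Y/5,Y]$, all $q\le D_0$ and $(a,q)=1$.
\end{Lem}

\begin{proof}
Only $O(Y/z)$ integers in the support of $g$ are not squarefree. On $n=p_1\cdots p_k$, with $k\le7$, the function $g$ depends only on the numbers $t_i=\log p_i/\log z\ge1$. It is constant on each of finitely many polytopes.

Twist by a character modulo $q$ and sum over one prime at a time. Each prime runs through $O(1)$ intervals above $z$, so \eqref{eq:char} applies with a total error $O(Yz^{-1/8}\LL^{O(1)})$. The principal character leaves the density
\[
\delta_g(x)=\frac\LL{\log x}\,\Gamma_g\Bigl(\frac{\log x}{\log z}\Bigr).
\]
Here $\Gamma_g=1$ for $g=1_\PP$. For $g=h_\pm$, the value $\Gamma_g(u)$ is given by \eqref{eq:eta} with $u$ in place of $U$, the function $\rho$ being unchanged. Near $u=U$ no face of the polytopes lies in a hyperplane $\sum t_i=u$. So $\Gamma_g$ is Lipschitz there, and the lemma follows.
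\end{proof}

Put $\delta=\delta_{1_\PP}+\delta_{h_+}-\delta_{h_-}$ and $f=1_J(\LL h-\delta\nu)$.

\medskip\noindent
{\it The major arcs.} Use Lemma~\ref{lem:3} for $h$. For $\delta\nu$ use the fundamental lemma with level $Y^{1/4}$, together with partial summation. It follows that the sum of $f$ over any interval of any residue class modulo $q\le Q$ is $O(Ye^{-c\sqrt\LL})$. (On non-reduced classes $f$ vanishes.) Hence $\widehat f\ll YQ^{11}e^{-c\sqrt\LL}$ on the major arcs. They have measure $O(Q^{12}/Y)$, so their contribution is negligible.

It remains to show that $\Xi_S(1_J\delta\nu)$ and $\Xi_S(1_Jh)$ are negligible. We use Buchstab's identity in the form
\beq\label{eq:Buch}
h(n)=h_0(n)1_{P^-(n)\ge z_0}-\sum_{z_0\le p<z}h_0(n)1_{P^-(n)=p}.
\eeq

\medskip\noindent
{\it The sums of type I.} Let $\lambda_e^+$ be the upper weights of the fundamental lemma, with sifting limit $z_0$ and level $D_0$. The function
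\beq\label{eq:r}
r(n)=\sum_{e\mid n}\lambda_e^+-1_{P^-(n)\ge z_0}
\eeq
lies between $0$ and the divisor function $\tau(n)$. Its sum over an interval of length $Y$ is $O(Y\exp(-\LL^{1/6}))$. By Cauchy's inequality, $\sum_{n\le Y}r(n)^2$ is negligible.

We may therefore replace $1_{P^-(n)\ge z_0}$ by $\sum_{e\mid n}\lambda_e^+$, both in $\nu$ and in the first term of \eqref{eq:Buch}. The divisors $d$ in \eqref{eq:h} are coprime to $e$, and they satisfy $d\le z^{v+1}=(Yz)^{1/2}$. Theorem~\ref{th:B} now applies to both sums, with $L=(Yz)^{1/2}D_0$ and with $\ve/2$ in place of $\ve$.

\medskip\noindent
{\it The bilinear sums.} Let $B$ be a large constant. Divide the primes in $[z_0,z)$ among $O(\LL^{B+1})$ intervals $(M,M']$ with $M'\le M(1+\LL^{-B})$. For $n=pm$ with $p\in(M,M']$ we have $h_0(n)=h_0(m)$. We replace $1_J(n)h_0(n)1_{P^-(n)=p}$ by
\[
b_M(m)=1_J(Mm)\,h_0(m)\,1_{P^-(m)>M}.
\]
This changes the sum in \eqref{eq:Buch} by $O(\LL)$ at any $n$. There is no change unless $n$ is within $O(Y\LL^{-B})$ of an endpoint of $J$, or $n$ has two prime factors in the same interval $(M,M']$. The change thus has squared norm $O(Y\LL^{3-B})$.

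Theorem~\ref{th:C} applies to each $M$. Since $B$ is arbitrary, Theorem~\ref{th:D} follows.\qed

\section{Proof of Theorem E}

Pair each set $A$ in the definition of $H_k$ with its complement, and use \eqref{eq:sym}. Almost everywhere on $\sum t_i=U$ we obtain $H_k=0$ for even $k$, and
\beq
H_3=4-2\sum_i\rho(t_i),\qquad H_5=-4-2\sum_i\rho(t_i)+2\sum_{i<j}\rho(t_i+t_j).
\eeq
Let $T_k$ be the integral of $|H_k|$ with respect to the measure in \eqref{eq:eta}. Since $2v+1=U$, at most one of three variables can exceed $v$. Hence $H_3\le0$, and
\beq\label{eq:T}
\eta_++\eta_-=T_3+T_5+T_7,\qquad\eta_+\le T_5+T_7.
\eeq

For $k=2$ and $k=3$, the measure in \eqref{eq:eta} with $s$ in place of $U$ has total mass
\[
m_2(s)=\log(s-1),\qquad m_3(s)=\frac12\log^2(s-1)+\Li\Bigl(\frac1{s-1}\Bigr)-\frac{\pi^2}6,
\]
respectively. Here $\Li(x)=\sum_{n\ge1}x^n/n^2$. Put
\beq
\phi(s)=\frac{U\,m_2(s)}{s(U-s)},\qquad \mathcal J(a,b)=\int_a^b\phi(s)\,m_3(U-s)\,ds.
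\eeq

\medskip\noindent
{\it Three factors.} We have $H_3=-2$ if all $t_i<v$, or if the largest $t_i$ lies in $(U/2,v+1)$. Otherwise $H_3=0$. In the first region we use $U/(t_1t_2t_3)=\sum_{i<j}1/(t_it_j)$ and symmetry. This gives $T_3=I_1+2I_2$, where
\beq
I_1=\int_1^v\log\frac v{v+1-t}\,\frac{dt}t,\qquad I_2=\int_v^{U/2}\phi(s)\,ds.
\eeq

\medskip\noindent
{\it Five factors.} Let $n_1$ be the number of pairs with $t_i+t_j\in(v,U/2)$, and $n_2$ the number with $t_i+t_j>v+1$. Two disjoint pairs cannot both have sum greater than $v$. So $n_1+n_2\le4$, and equality forces the four pairs to share an index.

If all $t_i<v$, then $H_5=6-2n_1-2n_2$. Otherwise one variable lies in $(v,U/2)$, and then $n_2=4$ and $H_5=0$. In either case
\beq\label{eq:H5}
|H_5|\le6-2n_1+2n_2+4\cdot1_{n_1=4}.
\eeq
The number of pairs with sum in $(a,b)$ has integral $\mathcal J(a,b)$. In particular, the total mass for $k=5$ is $\mathcal J(2,U-3)/10$.

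Suppose that $n_1=4$, with common index $1$. The four numbers $t_1+t_j$ range over a cube of side $1/2$, and the map from $(t_2,\dots,t_5)$ to these numbers has Jacobian of modulus $3$. The region therefore has volume at most $1/48$. On it $(U-2)/3\le t_1\le U/3$, whence
\[
t_1\cdots t_5\ge t_1(U-3-t_1)\ge(U-2)(2U-7)/9.
\]
There are five choices of the common index. So \eqref{eq:H5} gives
\beq\label{eq:T5}
T_5\le\frac35\mathcal J(2,U-3)-2\mathcal J(v,U/2)+2\mathcal J(v+1,U-3)+\frac U{32(U-2)(2U-7)}.
\eeq

\medskip\noindent
{\it Seven factors.} For $7\le U\le7.7$ we have trivially
\[
T_7\le\frac{2^7U(U-7)^6}{7!\,6!}<10^{-4}.
\]

Only one-dimensional integrals of explicit smooth functions remain. Their values, each with an error less than $10^{-4}$, are as follows.
\[
\begin{array}{c|ccccc}
U&I_1&I_2&\mathcal J(2,U-3)&\mathcal J(v,U/2)&\mathcal J(v+1,U-3)\\\hline
7.7&0.4558&0.2491&0.1985&0.0423&0.0020\\
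7&0.3948&0.2326&0.0820&0.0214&0
\end{array}
\]
For $U=7.7$ we get $T_3<0.9543$ and, by \eqref{eq:T5}, $T_5<0.0441$. Thus
\beq
\eta_++\eta_-<0.9985.
\eeq
For $U=7$ we get $T_3<0.861$, $T_5<0.013$ and $T_7=0$. By \eqref{eq:T},
\beq
6\eta_++\eta_-\le T_3+6T_5<0.94.
\eeq
Since $\eta_\pm$ depend continuously on $U$, Theorem~\ref{th:E} is proved.\qed

\section{Proof of Theorem F}

Call $D'\subset D$ \emph{large} if $|D'|\ge Y^{-o(1)}|D|$. Consider the numbers $\sigma$ for which, along some subsequence, there are large sets $D'$ with
\beq\label{eq:s}
|kD'-kD'|\le Y^{\sigma+o(1)}\quad\text{for every fixed }k.
\eeq
The value $\sigma=1$ is of this kind, and every such $\sigma$ is at least $\theta$. Let $s$ be their infimum. By a diagonal argument $s$ is itself of this kind. Fix a subsequence and sets $D'$ which satisfy \eqref{eq:s} with $\sigma=s$.

Put $u=u_{D'}$, and let $\pi_k$ be the $k$-fold convolution of $u_{D'}*u_{-D'}$. After passing to a further subsequence, we may assume that
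\[
\|\pi_k\|^2=Y^{-s_k+o(1)}\quad\text{for every fixed }k.
\]
The numbers $s_k$ increase to a limit $s_\infty\le1$.

\begin{Lem}\label{lem:4}
We have $s_\infty\ge s$.
\end{Lem}

\begin{proof}
Let $k\to\infty$ so slowly that $k\le\LL$ and that both $\|\pi_k\|^2$ and $\|\pi_{k+1}\|^2$ equal $Y^{-s_\infty+o(1)}$. We have $\|\pi_k*u\|\ge\|\pi_{k+1}\|$. The values of $\pi_k$ below $Y^{-2}$ contribute at most $Y^{-2}$ to its squared norm. Hence some dyadic level set $A=\{x:\lambda<\pi_k(x)\le2\lambda\}$ satisfies
\[
Y^{-s_\infty-o(1)}\le\lambda^2\|1_A*u\|^2\le\lambda^2|A|\le Y^{-s_\infty+o(1)}.
\]
Therefore $\|1_A*u\|^2\ge Y^{-o(1)}|A|$. Since $\lambda|A|\le1$, we also have $|A|\le Y^{s_\infty+o(1)}$.

Apply Theorem~\ref{th:G} with $B=D'$, $L=Y^2$ and $\ve$ tending to zero slowly. We obtain a large set $D''\subset D'$ with $|lD''-lD''|\le Y^{s_\infty+o(1)}$ for every fixed $l$. The definition of $s$ gives $s\le s_\infty$.
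\end{proof}

Write $a\gtrsim b$ for $a\ge\LL^{-O(1)}b$. Suppose that \eqref{eq:prod} is not negligible. Then its modulus is $\gtrsim Y$ for infinitely many $Y$, and we consider only these.

Put $\xi=\ve/(2j+2)$. By Lemma~\ref{lem:4} we may fix $k$ such that $\|\pi_k\|^2\le Y^{-s+\xi}$ for large $Y$. We now replace the factors in \eqref{eq:prod} one at a time. This is the device called stashing in \cite{Man}.

Let $\Phi_1$ be the product of $f$ with all the factors other than $u*g_1$. Cauchy's inequality gives
\[
\int_0^1|\widehat\Phi_1|^2|\widehat u|^2\gtrsim Y.
\]
Since $\|\Phi_1\|^2\le Y\LL^{O(1)}$, H\"older's inequality gives the same bound with $|\widehat u|^{2k}$ in place of $|\widehat u|^2$. In other words,
\[
\sum_x\pi_k(x)C(x)\gtrsim Y,\qquad\text{where}\quad C(x)=\sum_n\Phi_1(n)\Phi_1(n-x)\le Y\LL^{O(1)}.
\]
Let $S_1$ be the set of $x\in kD'-kD'$ at which $C(x)$ is at least half of this average. Then $\pi_k(S_1)\gtrsim1$, and so
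\beq
|S_1|\ge\pi_k(S_1)^2/\|\pi_k\|^2\ge Y^{s-2\xi}.
\eeq
Moreover $\sum_n\Phi_1(n)(u_{S_1}*\Phi_1)(n)\gtrsim Y$. Thus we may replace $u*g_1$ by $u_{S_1}*\Phi_1$, which is again bounded by $\LL^{O(1)}$.

After $j$ such steps we have
\beq\label{eq:stash}
\sum_nf(n)\prod_{i=1}^j(u_{S_i}*\Phi_i)(n)\gtrsim Y,
\eeq
where $S_i\subset kD'-kD'$, $|S_i|\ge Y^{s-2\xi}$ and $|\Phi_i|\le\LL^{O(1)}$.

Choose $x_i\in S_i$ independently and uniformly, and put $y_i=x_i-x_1$. Given $\mathbf y$, the element $x_1$ is uniform on $S_{\mathbf y}=\bigcap_i(S_i-y_i)$. The product in \eqref{eq:stash} is therefore the expectation over $\mathbf y$ of $u_{S_{\mathbf y}}*\Phi_{\mathbf y}$, where
\[
\Phi_{\mathbf y}(n)=\prod_i\Phi_i(n-y_i).
\]
By \eqref{eq:s}, $\mathbf y$ takes at most $Y^{(j-1)s+\xi}$ values. The probability that $|S_{\mathbf y}|<Y^{s-\ve}$ is thus at most
\[
Y^{(j-1)s+\xi}\cdot Y^{s-(2j+2)\xi}\cdot Y^{-j(s-2\xi)}=Y^{-\xi}.
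\]
These $\mathbf y$ contribute a negligible amount to \eqref{eq:stash}. For one of the remaining $\mathbf y$, Cauchy's inequality gives $\|u_S*f\|^2\gtrsim Y$ with $S=-S_{\mathbf y}$. But $S\subset[-Y,Y]$ and $|S|\ge Y^{\theta-\ve}$, contrary to the hypothesis.\qed

\section{Proof of Theorems 1 and 2}

Assume \eqref{eq:E}. Apply Theorem~\ref{th:F} to $D=\EE-N_0$ with $\theta=1/U+2\ve$, and replace $\EE$ by $N_0+D'$. Then $|\EE|\ge zY^{3\ve/2}$ for large $Y$. We write $\mathbb E_N$ for the average over $N\in\EE$. Put
\beq
I=(Y/5,Y/4],\qquad I'=[N_0-Y/4,\ N_0-Y/5+Y/\LL],\qquad Z=\mfS(N_0)|I|.
\eeq
Then $N-I\subset I'$ for $N\in\EE$, and $Z\gg Y$. In Case 1 we have $I'\subset[Y/5,Y]$. By \eqref{eq:div}, $\mfS(N)=(1+o(1))\mfS(N_0)$ on $\EE$.

Define
\beq
F_0(n)=\mathbb E_N\,\nu(N-n),\qquad F(n)=\frac{\varphi(W)}W\,\LL\;\mathbb E_N1_\PP(N-n).
\eeq
Both functions have the form $u_{D'}*g$ with $|g|\le\LL^{O(1)}$. The assumption on $\EE$ says that
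\beq\label{eq:zero}
F(n)=0\quad\text{for every prime }n.
\eeq

For $g=\nu$, $\LL1_\PP$, $\LL h_+$, $\LL h_-$ put $\gamma_g=1$, $1$, $\eta_+$, $\eta_-$, respectively. The fundamental lemma with level $D_0$, combined with Lemma~\ref{lem:3} in the last three cases, gives
\beq\label{eq:pair}
\sum_{n\in I}g(n)F_0(n)=(\gamma_g+o(1))Z.
\eeq
In Case 1 the same holds with $I'$ in place of $I$.

\begin{Lem}\label{lem:5}
There is an absolute constant $C$ such that, for these four functions $g$, every fixed $j\ge0$ and all sufficiently large $Y$,
\[
\sum_{n\in I}g(n)F_0(n)F(n)^j\le\bigl(C(j+2)\bigr)^{j+1}Z.
\]
\end{Lem}

\begin{proof}
Expand the $j+1$ averages. Tuples from $\EE$ with a repeated entry contribute a negligible amount. For any other tuple we must sift $j+2$ linear forms: the form $n$, and $j+1$ distinct forms $N-n$.

The variable $n$ lies in a class modulo $W$ with $(n(N_0-n),W)=1$. The proportion of such classes is $O(\mfS(N_0)(\varphi(W)/W)^2)$. In each class we sift by the primes above $w$. A form weighted by $\nu$ is sifted up to $z_0$, and every other form up to $y=Y^{1/(50(j+2))}$.

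Use the fundamental lemma in dimension $j+2$ with level $Y^{1/4}$. The dimension constant is $1+o(1)$, so the upper bound is at most twice the expected product. By \eqref{eq:div}, the primes modulo which two roots coincide alter this product by a factor $1+o(1)$. Finally,
\[
V^{-1}\prod_{w<p<z_0}\Bigl(1-\frac1p\Bigr)=\frac W{\varphi(W)},\qquad
\LL\prod_{w<p<y}\Bigl(1-\frac1p\Bigr)\le50(j+2)\frac W{\varphi(W)}.
\]
All the powers of $W/\varphi(W)$ cancel, and the lemma follows.
\end{proof}

By Theorem~\ref{th:E} we have $\eta_0>0$ in both cases. Put $\varrho=\eta_+/\eta_0$.

\begin{Lem}\label{lem:6}
Along a subsequence there are sets $\mathcal B\subset I$ such that $F=o(1)$ uniformly on $\mathcal B$, and
\beq\label{eq:B}
\sum_{n\in I\setminus\mathcal B}\nu(n)F_0(n)\le(\varrho+o(1))Z.
\eeq
\end{Lem}

\begin{proof}
For each of the four functions $g$, form the measure on $[0,\infty)$ which places the mass $g(n)F_0(n)/Z$ at the point $F(n)$, for every $n\in I$. By Lemma~\ref{lem:5}, along a subsequence these measures converge weakly, together with all their moments. Denote the limits by $m_\nu$, $m_\PP$, $m_+$, $m_-$.

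By Theorems~\ref{th:D} and~\ref{th:F}, the sum
\[
\sum_{n\in I}\bigl(\LL h(n)-\delta(n)\nu(n)\bigr)F_0(n)F(n)^j
\]
is negligible for every fixed $j\ge0$. Hence the positive measures $m_\PP+m_+$ and $m_-+\eta_0m_\nu$ have the same moments. By Lemma~\ref{lem:5} they have a finite exponential moment, so they are equal.

By \eqref{eq:zero}, $m_\PP$ is concentrated at $0$. By \eqref{eq:pair}, $m_+$ has total mass $\eta_+$. Consequently
\[
\eta_0\,m_\nu\bigl((0,\infty)\bigr)\le\eta_+ .
\]
It suffices to take $\mathcal B=\{n\in I:F(n)<\xi\}$, with $\xi$ tending to zero sufficiently slowly.
\end{proof}

We now turn to the other summand. For $\mathcal A\subset I$ put
\[
G_{\mathcal A}(m)=\mathbb E_N\,(\nu1_{\mathcal A})(N-m).
\]
This function is supported in $I'$, and $0\le G_{\mathcal A}\le F_0$. For every function $f$,
\beq\label{eq:adj}
\sum_mf(m)G_{\mathcal A}(m)=\sum_{n\in\mathcal A}\nu(n)\,\mathbb E_Nf(N-n).
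\eeq
By Cauchy's inequality, this is negligible whenever $\|u_{-D'}*(1_{I'}f)\|^2$ is negligible.

The function $F(n)$ vanishes unless $(N_0-n,W)=1$. By the upper bound sieve, the sum of $\nu(n)$ over such $n\in I$ is $O(Z\varphi(W)/W)$. So \eqref{eq:adj} and Lemma~\ref{lem:6} give
\beq\label{eq:few}
\LL\sum_pG_{\mathcal B}(p)=\frac W{\varphi(W)}\sum_{n\in\mathcal B}\nu(n)F(n)=o(Z).
\eeq

\medskip\noindent
{\bf Case 1.} By \eqref{eq:adj}, \eqref{eq:pair} and \eqref{eq:B},
\[
\sum_m\nu(m)G_{\mathcal B}(m)\ge(1-\varrho-o(1))Z.
\]
Apply Theorem~\ref{th:D} with $J=I'$ and $S=-D'$. Then use \eqref{eq:few}, and \eqref{eq:pair} for $I'$. We obtain
\begin{align*}
\eta_0(1-\varrho)Z&\le\LL\sum_mh(m)G_{\mathcal B}(m)+o(Z)\\
&\le\LL\sum_{m\in I'}h_+(m)F_0(m)+o(Z)=(\eta_++o(1))Z.
\end{align*}
Thus $\eta_0\le2\eta_+$, that is, $\eta_++\eta_-\ge1$. This contradicts Theorem~\ref{th:E} and proves Theorem~\ref{th:1}.

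\medskip\noindent
{\bf Case 2.} Put $\mathcal A=I\setminus\mathcal B$. By \eqref{eq:short} and the fundamental lemma,
\[
\log X\sum_pG_I(p)=(1+o(1))Z.
\]
In view of \eqref{eq:few},
\beq\label{eq:low}
\log X\sum_pG_{\mathcal A}(p)=(1+o(1))Z.
\eeq

Let $\lambda_d$ be the upper weights of the linear sieve of level $Y^{1/2}$ for the primes in $[z_0,Y^{1/4})$ (see \cite[Chapter 12]{FI}). Put
\[
\omega(m)=\sum_{d\mid m}\lambda_d,\qquad\overline\omega=\sum_d\frac{\lambda_d}d .
\]
Then $\omega\ge0$, and $\omega=1$ at the primes of $I'$. The upper function of the linear sieve equals $e^\gamma$ at the point $2$, where $\gamma$ is Euler's constant. By Mertens' theorem,
\beq\label{eq:lin}
V\overline\omega\le(4+o(1))/\LL.
\eeq

We claim that $\|u_{-D'}*f\|^2$ is negligible for $f=1_{I'}(\omega-\overline\omega)V\nu$. As after \eqref{eq:r}, we may replace $V\nu(m)$ by $\sum_{e\mid m}\lambda_e^+$; the moments of the divisor function on $I'$ are bounded by Shiu's theorem \cite{Shiu}. The resulting sum is of type I, with level $Y^{1/2}D_0$. Every $q\le Q$ is coprime to all the $d$, so
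\[
\gamma_q=\Bigl(\sum_d\frac{\lambda_d}d-\overline\omega\Bigr)\sum_{q\mid e}\frac{\lambda_e^+}e=0\qquad(q\le Q).
\]
The claim now follows from the second part of Theorem~\ref{th:B}.

On $I'$ we have $1_\PP\le V\omega\nu$. Combining the claim with \eqref{eq:adj}, \eqref{eq:B}, \eqref{eq:low} and \eqref{eq:lin}, we get
\[
(1+o(1))Z\le V\overline\omega\log X\sum_m\nu(m)G_{\mathcal A}(m)\le\Bigl(\frac{4\log X}{\log Y}\,\varrho+o(1)\Bigr)Z.
\]
Since $4\log X/\log Y\le48/7<7$, it follows that $7\varrho\ge1$, that is, $6\eta_++\eta_-\ge1$. This contradicts Theorem~\ref{th:E} and proves Theorem~\ref{th:2}.\qed

\end{document}
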